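\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newenvironment{dm}{\par\smallskip\noindent{\it Proof:} }{\qed\par\medskip}

\begin{document}

\title[Quantum groupoids which do not lift]{Finite quantum groupoids and fusion categories which do not lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum groupoids, fusion categories, liftings, Coxeter groups.}

\begin{abstract}
We construct fusion categories, and so semisimple finite quantum groupoids, in characteristics $2$ and $3$ whose fusion rules do not occur in characteristic zero. This answers negatively the lifting question of Etingof, Nikshych and Ostrik. The examples are indexed by the Weyl groups of types $B_n$, $F_4$ and $G_2$, and the smallest has eight simple objects.
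\end{abstract}

\maketitle

\section{Introduction}

Finite quantum groupoids, or weak Hopf algebras, are due to B\"ohm, Nill and Szlach\'anyi \cite{BNS}. Nikshych and Vainerman \cite{NV} showed that the $C^*$ ones describe the depth two inclusions of $II_1$ factors with finite index. Vallin \cite{V} computed them for the inclusions $R^H\subset R\rtimes K$ of Bisch and Haagerup \cite{BH} when $HK$ is a group: the quantum groupoid is then spanned by the squares $hk=k'h'$. Its structure constants lie in $\mathbb Z[1/|H\cap K|]$, so it can be reduced modulo almost every prime. One may ask, conversely, whether every semisimple quantum groupoid in characteristic $p$ is the reduction of one in characteristic zero.

For representation categories, this question was raised by Etingof, Nikshych and Ostrik \cite[Section 9]{ENO}. They proved that a fusion category in characteristic $p$ lifts to characteristic zero when its global dimension is not zero, and they asked whether every fusion category lifts, possibly to a ramified ring. The familiar examples of dimension zero, such as the vector spaces graded by a $p$-group or the Verlinde categories, do lift. To our knowledge no counterexample was known.

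In this article we give infinitely many. For a finite Coxeter system $(W,S)$, let $\cH(W)$ be the ring with $\mathbb Z$-basis $(T_w)_{w\in W}$ and unit $T_e$ in which, for $s\in S$,
\begin{equation}\label{hecke}
T_sT_w=\begin{cases}T_{sw}&\text{if }\ell(sw)>\ell(w),\\ T_{sw}+T_w&\text{if }\ell(sw)<\ell(w).\end{cases}
\end{equation}
We shall prove the following theorem.

\medskip
\noindent{\bf Theorem.} {\it Let $k$ be an algebraically closed field of characteristic $p$, and let $W$ be a Weyl group. Suppose that $p=2$ and $W$ is of type $B_n$ $(n\geq2)$ or $F_4$, or that $p=3$ and $W$ is of type $G_2$. Then:

i) there is a fusion category over $k$ with fusion ring $\cH(W)$;

ii) there is no fusion category in characteristic zero with fusion ring $\cH(W)$.

\noindent In particular, the category in i) has no lifting to characteristic zero, ramified or not.}

\medskip
\noindent{\bf Corollary.} {\it In characteristics $2$ and $3$ there are semisimple finite quantum groupoids, with commutative bases, which are not reductions of quantum groupoids in characteristic zero.}
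\medskip

The smallest example is a composition of two Fibonacci categories in characteristic $2$. It has eight simple objects, and it is generated by two objects $X,Y$ with
$$X^2\cong\one\oplus X,\qquad Y^2\cong\one\oplus Y,\qquad XYXY\cong YXYX .$$

Such compositions have been studied over $\mathbb C$. Solving a problem of Bisch and Haagerup, Liu \cite{Li} proved that two unitary Fibonacci categories can satisfy a braid relation of length at most $3$ only; Izumi, Morrison and Penneys \cite{IMP} obtained the existence results and the first non-existence results independently. Recently He and Liu \cite{HL} showed that the categories generated by any finite number of Fibonacci objects have the fusion rules \eqref{hecke}, and that the Coxeter exponents which occur are $2,3,\infty$. So statement ii) is largely contained in these works. We give a short proof of it which covers all the Galois conjugates and assumes no pivotal structure. The new statement is i): the braid relations of lengths $4$ and $6$, forbidden over $\mathbb C$, exist in characteristics $2$ and $3$. These are the characteristics of the special isogenies of the corresponding algebraic groups.

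In the second section we recall the definitions and the results we use. In the third we construct the categories of simply laced type from a family of weighted squares. Over $\mathbb C$ their existence is due to He and Liu, but we need them over a field of any characteristic, together with their diagram automorphisms. In the fourth section we fold them along an automorphism whose order is the characteristic, and this proves i). The fifth section proves ii) and the corollary.

Our method gives no example in characteristic $p\geq5$, and we do not know whether there is one. Another natural continuation would be to find all the fields over which a given ring $\cH(W)$ is a fusion ring.

\section{Quantum groupoids and fusion categories}

All along this article, $k$ is an algebraically closed field. We often omit the sign $\otimes$ between objects.

\subsection{Fusion categories and liftings}

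\subsubsection{\bf Definition} (\cite{ENO}, \cite{EGNO})
{\it A fusion category over $k$ is a semisimple rigid $k$-linear monoidal category with finite dimensional spaces of morphisms, finitely many classes of simple objects, and a simple unit $\one$. Its fusion ring is its Grothendieck ring, with the basis given by the simple objects.}

\subsubsection{\bf Results}\label{hayashi} (\cite[Section 7.23]{EGNO})
{\it The finite dimensional modules over a semisimple finite quantum groupoid $(A,\Gamma,\kappa,\epsilon)$, with the tensor product $\Gamma(1)(V\otimes V')$, form a fusion category as soon as the unit module is simple. Every fusion category is obtained in this way from a quantum groupoid with commutative bases.}

\subsubsection{\bf Definition and remark}\label{lifting}
Once bases are chosen in the spaces $\Hom(Z,XY)$, for $X,Y,Z$ simple, the associativity constraint of a fusion category $\cC$ is a family of invertible matrices satisfying the pentagon and unit equations. Let $O$ be a local integral domain of characteristic zero with residue field $k$. A {\it lifting} of $\cC$ to $O$ is a solution of the same equations with entries in $O$, whose reduction is the given one.

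Rigidity amounts to the non-vanishing of certain entries of these matrices and of their inverses, so it is inherited by any lifting. Hence a lifting gives a fusion category, over the algebraic closure of the field of fractions of $O$, with the same fusion ring as $\cC$.

\subsubsection{\bf Results}\label{zero}
In characteristic zero, every fusion category is defined over $\overline{\mathbb Q}$ \cite[Section 2]{ENO}, so one may suppose $k=\mathbb C$. We shall use the two following facts.

{\it i)} \cite[Remark 3.1 and Proposition 5.14]{ENO} {\it For every fusion category $\cD$ over $\mathbb C$ there is a spherical fusion category $\widetilde\cD$ with a tensor functor $\widetilde\cD\to\cD$ which sends simple objects to simple objects. Over each simple object of $\cD$ lie exactly two simple objects, and their dimensions are opposite.}

{\it ii)} \cite[Theorem 2.13 and Corollary 2.14]{O2} {\it Let $\mathcal E$ be a spherical fusion category over $\mathbb C$ and $\chi$ a character of its fusion ring. Put
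$$\dim\mathcal E=\sum_X\dim(X)^2,\qquad f_\chi=\sum_X\chi(X)\chi(X^*),$$
where $X$ runs through the classes of simple objects. Then $\dim\mathcal E/f_\chi$ is an algebraic integer.}

\subsection{The Fibonacci category and the Hecke fusion rules}

\subsubsection{\bf Notations}\label{fib}
Fix $a\in k$ with $a^2+a=1$. The Fibonacci category $\cF$ has two simple objects $\one,\tau$, with $\tau\tau\cong\one\oplus\tau$. In suitable bases, its associativity constraint is equal to $1$ on every one-dimensional space $\Hom(T,XYZ)$, for $X,Y,Z,T$ simple. The only other non-zero space is $\Hom(\tau,\tau\tau\tau)$. In the bases indexed by the intermediate object, in the order $(\one,\tau)$, the constraint on it is
$$F=\begin{pmatrix}a&1\\ a&-a\end{pmatrix},\qquad\text{and one has }F^2=1 .$$
These matrices satisfy the pentagon equation over $\mathbb C$ (see \cite{O1}), hence over $\mathbb Z[x]/(x^2+x-1)$, hence over $k$. As $a\neq0$, the category $\cF$ is rigid.

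\subsubsection{\bf Notations}
Let $(W,S)$ be a finite Coxeter system. We denote by $e$ its unit, by $m_{st}$ the order of $st$, and by $W_J$ the subgroup generated by $J\subset S$. We write $x<sx$ when $\ell(x)<\ell(sx)$, and likewise on the right. The ring $\cH(W)$ is a Hecke algebra: it is presented by the generators $T_s$, the relations $T_s^2=1+T_s$, and the braid relations \cite[Chapter 7]{Hu}.

\section{The categories of simply laced type}

In this section the characteristic of $k$ is arbitrary, and $m_{st}\in\{2,3\}$ for all $s\neq t$. We follow the classical construction of Hecke algebras by commuting left and right operators \cite[Chapter 7]{Hu}. Here the commutation is a connection in the sense of Ocneanu \cite{Oc}, and the braid relations express its flatness.

\subsection{Weighted squares}

\subsubsection{\bf Notations}
Let $\cM$ be the category of finite dimensional $W$-graded vector spaces. We identify its simple objects with the elements of $W$.

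Fix $s\in S$. For each pair $\{x,sx\}$ with $x<sx$, identify the subcategory spanned by $x,sx$ with $\cF$, by $x\mapsto\one$, $sx\mapsto\tau$. The left regular module structures of these copies of $\cF$ make $\cM$ a left $\cF$-module category. We call this the {\it left $s$-structure} and denote by $L_s$ the action of $\tau$. So
$$L_s(x)=sx\quad\text{if }x<sx,\qquad L_s(x)=sx\oplus x\quad\text{if }sx<x .$$
The summands of $L_s(x)$ are the ends of the {\it left $s$-steps} starting from $x$. In the first case there is one step, which goes {\it up}. In the second case there are two, one going {\it down} to $sx$ and a {\it flat} one staying at $x$.

Using the pairs $\{x,xu\}$, we define in the same way, for $u\in S$, the {\it right $u$-structure}, the functor $R_u$ and the right $u$-steps. If a product of functors $L_s$ and $R_u$ is applied to $x$, the component of degree $y$ of the result has for basis the paths from $x$ to $y$ whose successive steps have the prescribed types.

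\subsubsection{\bf Lemma}\label{squares}
{\it For all $s,u\in S$, the left $s$-structure and the right $u$-structure are part of an $\cF$-bimodule structure on $\cM$. Its constraint $\sigma_{s,u}:L_sR_u\to R_uL_s$ acts as follows on the paths of length two from $x$ to $y$.

i) If $x=y$ and $sx=xu<x$, there are two paths on each side, namely (down, up) and (flat, flat). In these ordered bases, the matrix of $\sigma_{s,u}$ is $F$.

ii) In all the other cases there is at most one path on each side. The first is sent to the second with coefficient $1$, and they have the same number of down steps.}

\begin{dm}
We treat separately each double coset $\{z,sz,zu,szu\}$, where $z$ has minimal length.

If $sz\neq zu$, then $\ell(szu)=\ell(z)+2$. Identify the corresponding subcategory with $\cF\boxtimes\cF$ by $s^izu^j\mapsto\tau^i\boxtimes\tau^j$, for $i,j\in\{0,1\}$. The left structure acts on the first factor and the right structure on the second, so we have a bimodule. Its constraint exchanges the two steps with coefficient $1$, and each step remains up, down or flat.

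If $sz=zu$, the two identifications of this subcategory with $\cF$ coincide, and we take the regular bimodule. Its constraint is the associativity constraint of $\cF$. The paths from $\one$ to $\one$, from $\one$ to $\tau$ and from $\tau$ to $\one$ are, on both sides, (up, down), (up, flat) and (flat, down). The paths from $\tau$ to $\tau$ are those of i). We conclude by \ref{fib}.
\end{dm}

\subsubsection{\bf Definition}
{\it An object of $\cZ$ is a $k$-linear functor $X:\cM\to\cM$ equipped, for every $u\in S$, with a structure of module functor for the right $u$-structure. The morphisms of $\cZ$ are the natural transformations compatible with all these structures.}

\medskip
Under composition, $\cZ$ is a strict monoidal, additive, $k$-linear category.

\subsubsection{\bf Lemma}\label{eval}
{\it i) For every $s\in S$, the functor $L_s$, with the constraints $(\sigma_{s,u})_{u\in S}$, is a self-dual object of $\cZ$, and $L_sL_s\cong\one\oplus L_s$ in $\cZ$.

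ii) For all $X,Y$ in $\cZ$, the evaluation $\Hom_\cZ(X,Y)\to\Hom_\cM(X(e),Y(e))$ is injective.}

\begin{dm}
By Lemma \ref{squares}, the left $s$-structure is a monoidal functor from $\cF$ to $\cZ$. This gives i). Let $f$ be a morphism of $\cZ$. If $x<xu$, then $xu=R_u(x)$, and the module structures identify $f_{xu}$ with $R_u(f_x)$. So $f_e=0$ implies $f_x=0$ for all $x$, by induction on $\ell(x)$.
\end{dm}

\subsection{The braid relations}

\subsubsection{\bf Lemma}\label{ranktwo}
{\it Suppose $S=\{s,t\}$. If $m_{st}=2$, then $L_sL_t\cong L_tL_s$ in $\cZ$. If $m_{st}=3$, then $L_sL_tL_s\cong L_tL_sL_t$ in $\cZ$.}

\begin{dm}
Let $\Delta$ be the longest element of $W$ and $\bi,\bi'$ its two reduced words. Let $L_\bi,L_{\bi'}$ be the corresponding products in $\cZ$. Both send $e$ to $\Delta$.

If $\bj$ is a reduced word of $x\in W$, let $R_\bj$ be the corresponding product of functors $R_u$, so that $R_\bj(e)=x$. Moving all the left steps past all the right steps with the constraints $\sigma$, we get an isomorphism
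$$Z_{\bi,\bj}:\ L_\bi(x)=L_\bi R_\bj(e)\longrightarrow R_\bj L_\bi(e)=R_\bj(\Delta),$$
and likewise $Z_{\bi',\bj}$. Put
$$U^\bj=Z_{\bi',\bj}^{-1}Z_{\bi,\bj}:\ L_\bi(x)\longrightarrow L_{\bi'}(x).$$

Suppose that $U^\bj$ depends only on $x$, and call it $U_x$. Let $x<xu$. For the right $u$-structure, the subcategory spanned by $x,xu$ is a free module generated by $x$. So $U_x$ extends uniquely to an isomorphism between the restrictions of the module functors $L_\bi$ and $L_{\bi'}$. The value of this extension at $xu$ is $U^{\bj u}=U_{xu}$, by construction. Hence $(U_x)_{x\in W}$ is an isomorphism in $\cZ$.

As $\Delta$ is the only element with more than one reduced word, it remains to prove that $U^\bi=U^{\bi'}$. We compare their components of a given degree $y$. For $\bj\in\{\bi,\bi'\}$, the maps $Z_{\bi,\bj}$ and $Z_{\bi',\bj}$ are products of $m_{st}^2$ elementary exchanges. These are invertible, so at every stage the number of paths from $e$ to $y$ is the multiplicity of $y$ in $L_\bi(\Delta)$ or in $L_{\bi'}(\Delta)$. A direct computation gives
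$$L_\bi(\Delta)\cong L_{\bi'}(\Delta)\cong\begin{cases}e\oplus s\oplus t\oplus\Delta&\text{if }m_{st}=2,\\ e\oplus s\oplus t\oplus st\oplus ts\oplus\Delta\oplus\Delta&\text{if }m_{st}=3.\end{cases}$$

If the multiplicity of $y$ is one, case i) of Lemma \ref{squares} never occurs, since it involves two paths. Every exchange then sends the unique path to the unique path with coefficient $1$, and so do $U^\bi$ and $U^{\bi'}$.

There remains the case $m_{st}=3$, $y=\Delta$, with two paths at every stage. For any prescribed sequence of types, there is exactly one path starting from $e$ which has no down step. At the first stage it ends at $\Delta$, and by Lemma \ref{squares} this remains true at every stage. Order each basis so that this path comes second, and consider one exchange.

If both paths fall under case ii) of Lemma \ref{squares}, the matrix of the exchange is the identity, because the number of down steps is preserved. Otherwise one of them falls under case i). Then the two paths differ only in the two steps being exchanged, which are (down, up) for the first and (flat, flat) for the second, and the matrix is $F$.

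So the matrices of $U^\bi$ and $U^{\bi'}$ in degree $\Delta$ are powers of $F$. Now the automorphism of $W$ which exchanges $s$ and $t$ preserves the whole construction and the ordering of the bases. Hence, as matrices, $Z_{\bi',\bi'}=Z_{\bi,\bi}$ and $Z_{\bi,\bi'}=Z_{\bi',\bi}$. This gives
$$U^{\bi'}=Z_{\bi',\bi'}^{-1}Z_{\bi,\bi'}=Z_{\bi,\bi}^{-1}Z_{\bi',\bi}=(U^\bi)^{-1},$$
and $(U^\bi)^{-1}=U^\bi$ because $F^2=1$.
\end{dm}

\subsubsection{\bf Proposition}\label{braid}
{\it For any $S$, the objects $(L_s)_{s\in S}$ of $\cZ$ satisfy the braid relations of $W$ up to isomorphism.}

\begin{dm}
Let $J=\{s,t\}$. Let $\cM_J$ be the category built from $W_J$, and $U$ the isomorphism given by Lemma \ref{ranktwo}. Let $D$ be the set of the elements of minimal length in the cosets $W_Jd$. For $d\in D$ and $x\in W_J$, one has $\ell(xd)=\ell(x)+\ell(d)$. So $x\mapsto xd$ identifies $\cM_J$ with a subcategory $\cM_Jd$ of $\cM$, compatibly with the left $s$- and $t$-structures. As $\cM=\bigoplus_{d\in D}\cM_Jd$, putting $U$ on each summand gives an isomorphism of functors on $\cM$.

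We must check that it is compatible with the right $u$-structure, for each $u\in S$. By Deodhar's lemma \cite[Lemma 2.1.2]{GP}, for $d\in D$, either $du\in D$, or $du=rd$ for some $r\in J$.

In the first case we may suppose $d<du$. The cosets $W_Jd$ and $W_Jdu$ are distinct, so $sz\neq zu$ and $tz\neq zu$ for every $z$ in their union. By the proof of Lemma \ref{squares}, the sum $\cM_Jd\oplus\cM_Jdu$ is identified with $\cM_J\boxtimes\cF$, where $L_s,L_t$ act on the first factor and $R_u$ acts on the second. Our isomorphism is $U\boxtimes\mathrm{id}$, which is compatible with the right structure.

In the second case, $(xd)u=(xr)d$ for all $x\in W_J$. So $xd<xdu$ if and only if $x<xr$. Moreover, for $v\in J$, one has $v(xd)=(xd)u$ if and only if $vx=xr$. Hence the identification of $\cM_Jd$ with $\cM_J$ carries the right $u$-structure to the right $r$-structure, and $\sigma_{v,u}$ to $\sigma_{v,r}$. The compatibility follows from Lemma \ref{ranktwo}.
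\end{dm}

\subsubsection{\bf Theorem and notations}\label{simply}
{\it Let $W$ be simply laced. There is a strict fusion category $\cC(W)$ over $k$, with simple objects $(L_w)_{w\in W}$ and fusion ring $\cH(W)$. The group of automorphisms of the Coxeter diagram acts on $\cC(W)$ by strict $k$-linear monoidal automorphisms, and $\gamma(L_w)\cong L_{\gamma(w)}$.}

\begin{dm}
For $w\in W$, let $L_w$ be the product of the $L_s$ along a reduced word of $w$. By Proposition \ref{braid} and Matsumoto's theorem, its class in $\cZ$ does not depend on the word. One has $L_w(e)=w$. So by Lemma \ref{eval} ii), $\End(L_w)=k$ and $\Hom(L_w,L_{w'})=0$ for $w\neq w'$. Hence the full subcategory $\cC(W)$ of the objects of $\cZ$ which are isomorphic to finite direct sums of the $L_w$ is semisimple.

If $w<sw$, then $L_sL_w\cong L_{sw}$. If $sw<w$, then
$$L_sL_w\cong L_sL_sL_{sw}\cong L_{sw}\oplus L_w$$
by Lemma \ref{eval} i). So $\cC(W)$ is closed under tensor products and has the fusion rules \eqref{hecke}. As the $L_s$ are self-dual, $L_{w^{-1}}$ is a dual of $L_w$ on both sides.

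A diagram automorphism $\gamma$ acts on $\cM$ by permuting the degrees. It carries the left $s$-structure, the right $u$-structure and $\sigma_{s,u}$ to the same data for $\gamma(s)$ and $\gamma(u)$. So conjugation by $\gamma$ is a strict monoidal automorphism of $\cZ$ sending $L_s$ to $L_{\gamma(s)}$, and it preserves $\cC(W)$.
\end{dm}

\section{Folding in characteristic $p$}

From now on $k$ has characteristic $p>0$.

\subsection{The Tate quotient}

The construction below is a form of the Brauer construction. It is close to Lusztig's folding modulo traceless objects \cite[Chapter 11]{Lu} and to Ostrik's Frobenius functor \cite{O3}. We prove the few facts we need.

\subsubsection{\bf Definition and notations}
Let $\cC$ be a strict fusion category over $k$, and $\gamma$ a strict $k$-linear monoidal automorphism of $\cC$ with $\gamma^p=\mathrm{id}$. An {\it equivariant object} is an object $X$ with an isomorphism $\theta_X:\gamma(X)\to X$ such that
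$$\theta_X\circ\gamma(\theta_X)\circ\cdots\circ\gamma^{p-1}(\theta_X)=\mathrm{id}_X .$$
Direct sums and tensor products of equivariant objects are equivariant. If $X,Y$ are equivariant, the formula $\gamma\cdot f=\theta_Y\gamma(f)\theta_X^{-1}$ defines an action of $\mathbb Z/p\mathbb Z$ on $\Hom_\cC(X,Y)$, compatible with composition and tensor products. Put $Nf=\sum_{i=0}^{p-1}\gamma^i\cdot f$.

The {\it Tate quotient} $\cT$ has the equivariant objects as objects, and
$$\Hom_\cT(X,Y)=\Hom_\cC(X,Y)^\gamma\,/\,N\Hom_\cC(X,Y).$$
If $g$ is invariant, then $g\circ Nf=N(g\circ f)$ and $g\otimes Nf=N(g\otimes f)$, and the same holds on the other side. So $\cT$ is an additive $k$-linear monoidal category.

\subsubsection{\bf Lemma}\label{tate}
{\it Call a simple object $X$ of $\cC$ fixed when $\gamma(X)\cong X$.

i) A fixed simple object $X$ underlies an equivariant object $\widehat X$, unique up to invariant isomorphism.

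ii) If $X,Y$ are fixed simple objects, then $\End_\cT(\widehat X)=k$, and $\Hom_\cT(\widehat X,\widehat Y)=0$ when $X\not\cong Y$.

iii) The object $\widehat{X^*}$ is a dual of $\widehat X$ in $\cT$, on both sides.

iv) Let $Y$ be an equivariant object which contains each fixed simple object at most once. Then in $\cT$, the object $Y$ is isomorphic to the direct sum of the $\widehat X$, where $X$ runs through the fixed simple constituents of $Y$.}

\begin{dm}
We shall use the fact that $\mathbb Z/p\mathbb Z$ acts trivially on any one-dimensional $k$-vector space.

i) For any isomorphism $\theta:\gamma(X)\to X$, the product $\theta\circ\gamma(\theta)\circ\cdots\circ\gamma^{p-1}(\theta)$ is a non-zero scalar $c$. Then $c^{-1/p}\theta$ is an equivariant structure. If two equivariant objects are simple and isomorphic in $\cC$, the space of morphisms between them is one-dimensional, so any isomorphism is invariant.

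ii) On $\End_\cC(X)=k$, the map $N$ is the multiplication by $p$, which is zero. The second assertion is clear.

iii) The spaces $\Hom_\cC(X^*X,\one)$ and $\Hom_\cC(\one,XX^*)$ are one-dimensional. So the evaluation and coevaluation morphisms are invariant, and they define a duality in $\cT$. The same applies on the other side.

iv) For a simple object $X$, let $e_X\in\End_\cC(Y)$ be the projection on the isotypic component of type $X$. One has $\gamma\cdot e_X=e_{\gamma(X)}$. If $X$ is a fixed constituent, $e_X$ is invariant, and its image is an equivariant summand of $Y$, isomorphic to $\widehat X$ by i). The classes which are not fixed fall into orbits of cardinality $p$, and the sum of the $e_X$ over such an orbit is $Ne_X$. So the identity of the complementary summand of $Y$ is zero in $\cT$.
\end{dm}

\subsection{The categories of types $B_n$, $F_4$ and $G_2$}

\subsubsection{\bf Results and notations}\label{steinberg}
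Let $(\widetilde W,\widetilde S)$ be a finite simply laced Coxeter system, with length function $\widetilde\ell$. Let $\gamma$ be a diagram automorphism of order $p$ such that the elements of each orbit $I\subset\widetilde S$ commute. For $A\subset I$, put $s_A=\prod_{s\in A}s$. We use the following theorem of Steinberg \cite[Section 1]{St}.

{\it The group $W$ of the fixed points of $\gamma$ in $\widetilde W$ is a Coxeter group, whose generators are the elements $s_I$. For $w\in W$, one has $w<s_Iw$ in $W$ if and only if $\widetilde\ell(s_Iw)=\widetilde\ell(w)+|I|$.}

The cases we need are the following.
$$\begin{array}{c|ccc}
\widetilde W&A_{2n-1}&E_6&D_4\\ \hline
p&2&2&3\\
W&B_n&F_4&G_2
\end{array}$$

\subsubsection{\bf Theorem}\label{folded}
{\it In the situation of \ref{steinberg}, there is a fusion category over $k$ with fusion ring $\cH(W)$.}

\begin{dm}
Let $\cT$ be the Tate quotient of the category $\cC(\widetilde W)$ of Theorem \ref{simply}, for the action of $\gamma$. The fixed simple objects of $\cC(\widetilde W)$ are the $L_w$ with $w\in W$. Put $X_w=\widehat{L_w}$, and let $\cT(W)$ be the full subcategory of the objects of $\cT$ which are isomorphic to finite direct sums of the $X_w$. By Lemma \ref{tate} ii), it is semisimple, with pairwise non-isomorphic simple objects $(X_w)_{w\in W}$. The unit is $X_e$.

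Let $I$ be an orbit in $\widetilde S$ and $w\in W$. If $w<s_Iw$, the lengths add up in $\widetilde W$, so $L_{s_I}L_w\cong L_{s_Iw}$. By Lemma \ref{tate} i),
$$X_{s_I}X_w\cong X_{s_Iw}.$$

If $s_Iw<w$, put $w'=s_Iw$. Then $L_w\cong L_{s_I}L_{w'}$, and $\widetilde\ell(s_Aw')=|A|+\widetilde\ell(w')$ for every $A\subset I$. The objects $L_s$, $s\in I$, commute with each other, so in $\cC(\widetilde W)$ we have
$$L_{s_I}L_w\cong\Big(\prod_{s\in I}L_sL_s\Big)L_{w'}\cong\Big(\prod_{s\in I}(\one\oplus L_s)\Big)L_{w'}\cong\bigoplus_{A\subset I}L_{s_Aw'}.$$
These summands are simple and pairwise non-isomorphic. Since $\gamma(s_Aw')=s_{\gamma(A)}w'$ and $I$ is a single orbit, the only fixed ones are given by $A=\emptyset$ and $A=I$. By Lemma \ref{tate} iv),
$$X_{s_I}X_w\cong X_{s_Iw}\oplus X_w\quad\text{in }\cT .$$

The first formula shows that each $X_w$ is a product of objects $X_{s_I}$. The two formulas together show that $\cT(W)$ is closed under tensor products and has the fusion rules \eqref{hecke}. It is rigid by Lemma \ref{tate} iii).
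\end{dm}

\section{The obstruction in characteristic zero}

\subsection{Braid relations of lengths four and six}

\subsubsection{\bf Notations}
Let $W$ be the dihedral group generated by $s,t$, with $m=m_{st}\in\{4,6\}$. As $m$ is even, all the reduced words of an element $w$ contain the same number $\ell_s(w)$ of letters $s$ and the same number $\ell_t(w)$ of letters $t$. Put
$$P(x,y)=\sum_{w\in W}x^{\ell_s(w)}y^{\ell_t(w)}=(1+x)(1+y)\sum_{i=0}^{m/2-1}(xy)^i .$$
Let $\phi=(1+\sqrt5)/2$. The numbers $\phi^2$ and $\phi^{-2}$ are the two roots of $q^2-3q+1$, and they are algebraic units. If $q$ is either of them, then
$$(1+q)^2=5q,\qquad 1+q^2=3q,\qquad 1+q^2+q^4=8q^2 .$$
So $P$ takes the following values.
\begin{equation}\label{table}
\begin{array}{c|cc}
&P(q,q)&P(q,q^{-1})\\ \hline
m=4&15\,q^2&10\\
m=6&40\,q^3&15
\end{array}
\end{equation}
In each line, neither entry divides the other in the ring of algebraic integers.

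\subsubsection{\bf Proposition}\label{obstruction}
{\it For $m=4$ or $m=6$, no fusion category in characteristic zero has fusion ring $\cH(W)$.}

\begin{dm}
Let $\cD$ be such a category over $\mathbb C$, with simple objects $(Y_w)_{w\in W}$. The objects $Y_s,Y_t$ are self-dual, so $Y_w^*\cong Y_{w^{-1}}$. Let $\widetilde\cD$ be the spherical category of \ref{zero} i), and choose simple objects $\widetilde Y_s,\widetilde Y_t$ over $Y_s,Y_t$.

The object $\widetilde Y_s\widetilde Y_s^*$ is the sum of $\one$ and of a simple object lying over $Y_s$. So $d=\dim\widetilde Y_s$ satisfies $d^2=1\pm d$, and $q_s=d^2$ belongs to $\{\phi^2,\phi^{-2}\}$. Define $q_t$ in the same way. The product of the objects $\widetilde Y_s,\widetilde Y_t$ along a reduced word of $w$ is a simple object over $Y_w$. The square of its dimension is $q_s^{\ell_s(w)}q_t^{\ell_t(w)}$. Hence
$$\dim\widetilde\cD=2P(q_s,q_t).$$

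Now let $\alpha,\beta$ be any two roots, equal or not, of $x^2=1+x$. Since $m$ is even, the formulas $T_s\mapsto\alpha$, $T_t\mapsto\beta$ respect the braid relation, and so define a character of $\cH(W)$. Composing it with the functor $\widetilde\cD\to\cD$, we get a character $\chi$ of the fusion ring of $\widetilde\cD$, with
$$f_\chi=2P(\alpha^2,\beta^2).$$

By \ref{zero} ii), $P(\alpha^2,\beta^2)$ divides $P(q_s,q_t)$. But $(\alpha^2,\beta^2)$ can be any pair of elements of $\{\phi^2,\phi^{-2}\}$. Take $\alpha\neq\beta$ if $q_s=q_t$, and $\alpha=\beta$ if $q_s\neq q_t$. Then one entry in a line of \eqref{table} divides the other, which is a contradiction.
\end{dm}

\subsection{Proof of the results of the introduction}

\subsubsection{\bf Proof of the theorem}
Statement i) is Theorem \ref{folded}, applied to the three cases listed in \ref{steinberg}.

For ii), each of the groups $B_n$, $F_4$, $G_2$ has two generators $s,t$ with $m_{st}\in\{4,6\}$. Put $J=\{s,t\}$. In a fusion category with fusion ring $\cH(W)$, the simple objects indexed by $W_J$ span a fusion subcategory with fusion ring $\cH(W_J)$. By Proposition \ref{obstruction}, this is impossible in characteristic zero.

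The last assertion follows from ii) and \ref{lifting}. \qed

\subsubsection{\bf Proof of the corollary}
By \ref{hayashi}, the category $\cT(W)$ is the category of modules over a semisimple quantum groupoid $A$ with commutative bases. Let $O$ be a complete discrete valuation ring of characteristic zero, with residue field $k$ and field of fractions $K$. Suppose that $A$ is the reduction of a quantum groupoid $A_O$ over $O$, which is free of finite rank as an $O$-module.

As $A$ is a product of matrix algebras over $k$, lifting idempotents shows that $A_O$ is a product of matrix algebras over $O$. Let $(V_w)_{w\in W}$ be its column modules. Every $A_O$-module which is free of finite rank over $O$ is a direct sum of the $V_w$. Its multiplicities can be read either over $k$ or over $\overline K$.

This applies to the modules $\Gamma(1)(V_x\otimes V_y)$ and to the unit module. Indeed they are images of idempotent maps on free $O$-modules, so they are free and their formation commutes with change of scalars. Hence the modules over $A_O\otimes_O\overline K$ form a fusion category with fusion ring $\cH(W)$, which contradicts statement ii) of the theorem. \qed

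\subsubsection{\bf Remark}
By the lifting theorem of \cite{ENO}, the categories $\cT(W)$ have global dimension zero in $k$. In rank two this can be read in \eqref{table}. In the category $\cC(\widetilde W)$, each $L_s$ has squared norm $q=a^{-2}$. So the two generators of $\cT(W)$ have squared norms $q$ and $q^p$. For $p=2$ or $3$, the polynomial $x^2+x-1$ is irreducible over $\mathbb F_p$, so $a^p=-a^{-1}$ and $q^p=q^{-1}$. The global dimension is therefore $P(q,q^{-1})$. This is $10$ for $B_2$ in characteristic $2$, and $15$ for $G_2$ in characteristic $3$.

\end{document}
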